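\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm}
\title{Spaces of near-homeomorphisms of high-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{fact}{Fact}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\oH}{\overline{\mathcal H}}
\newcommand{\CE}{\mathcal{CE}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}

\begin{document}

\begin{abstract}
Let $M$ be a compact manifold of dimension at least $11$ or a compact Hilbert cube manifold, and let $\oH(M)$ be the closure of its homeomorphism group in the space of self-maps. We construct a compact family in $\oH(M)$ which cannot be approximated by continuous families of homeomorphisms. Hence the cell-like approximation theorems of Siebenmann and Chapman have no canonical version. As an application we show that no nonempty open subset of $\oH(M)$ is an ANR, and that the space of cell-like self-maps of $M$ is not an ANR. In particular, neither space is an $\ell_2$-manifold.
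\end{abstract}

\maketitle

\section{Introduction}

The function spaces of geometric topology have long been expected to be ANRs, and in fact $\ell_2$-manifolds. For homeomorphism groups this was proved by R.\,Luke and W.\,K.\,Mason \cite{LM} in the case of compact 2-manifolds, and by S.\,Ferry \cite{Fe} and H.\,Toru\'nczyk \cite{To1} in the case of compact $Q$-manifolds, where $Q$ is the Hilbert cube. T.\,Yagasaki \cite{Ya} proved it for spaces of embeddings of compact polyhedra into 2-manifolds, by choosing ambient homeomorphisms continuously and so reducing the question to the homeomorphism group. In this paper we consider the other classical space attached to the homeomorphism group, its closure. We show that in high dimensions approximating homeomorphisms cannot be chosen continuously, and that the closure is not an ANR.

Let $M$ be a compact topological $n$-manifold, possibly with boundary, or a compact $Q$-manifold, and let $K \neq M$ be a closed subset of $M$. We give the space $\cC(M)$ of self-maps of $M$ the sup-metric $d$. We write $\cH_K(M)$ for the group of homeomorphisms which fix $K$ pointwise and $\oH_K(M)$ for its closure in $\cC(M)$, omitting $K$ when it is empty. The elements of $\oH(M)$ are the near-homeomorphisms. They lie in the subspace $\CE(M)$ of cell-like maps (see \S4). The approximation theorems of L.\,C.\,Siebenmann \cite{Si} and T.\,A.\,Chapman \cite{Ch} say that $\oH(M) = \CE(M)$ if $M$ is a closed manifold of dimension $n \geq 5$ or a compact $Q$-manifold.

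W.\,E.\,Haver \cite{Ha1} showed in 1974 that for an $n$-manifold the space $\oH(M)$ is homogeneous and weakly locally contractible. Two basic questions remained (see the problem lists \cite{Ge, We}). Can near-homeomorphisms be approximated by homeomorphisms canonically, that is, continuously in the given map? Is $\oH(M)$ an ANR? Families with finitely many parameters give no obstruction to the first question, because $\cH(M)$ is uniformly locally contractible in the metric $d$ (cf.\,\cite{Ha1, Hu}). Our main result is that a compact family does.

\begin{theorem}
Suppose $M$ is a compact $n$-manifold with $n \geq 11$ or a compact $Q$-manifold. For every nonempty open subset $\cU$ of $\oH_K(M)$ there exist a compactum $X$, a map $p : X \to \cU$ and an $\varepsilon > 0$ such that no map $X \to \cH(M)$ is $\varepsilon$-close to $p$.
\end{theorem}

This answers the first question in the negative.

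\begin{corollary}
For $M$ as in Theorem 1.1 there is an $\varepsilon > 0$ such that no map $\oH(M) \to \cH(M)$ is $\varepsilon$-close to the identity. Moreover, there is no homotopy $\varphi_t$ of $\oH(M)$ with $\varphi_0 = id$ and $\varphi_t(\oH(M)) \subset \cH(M)$ for $t > 0$.
\end{corollary}

The second question owes much of its interest to the Homeomorphism Group Problem, which asks whether the group $\cH_\partial(D^n)$ of homeomorphisms of the $n$-disk fixing the boundary is an ANR. The complement of this group in its closure is locally homotopy negligible. So if the closure were an ANR, then the group would be one too \cite{To2} (cf.\,\cite{Ha3}). The family of Theorem 1.1 shows that this route is closed.

\begin{theorem}
{\rm (i)} For $M$ as in Theorem 1.1, no nonempty open subset of $\oH_K(M)$ is an ANR, and $\CE(M)$ is not an ANR. \\
{\rm (ii)} For $n \geq 11$ the complete separable metric space $\oH_\partial(D^n)$ is contractible and has a base of contractible open sets, but it is not an ANR.
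\end{theorem}

Thus for a compact $Q$-manifold the group $\cH(M)$ is an $\ell_2$-manifold, while its closure is nowhere locally an ANR. Locally contractible spaces which are not ANRs are well known, the most striking being the metric linear space of R.\,Cauty \cite{Ca}. Those examples were built for the purpose, whereas the space in (ii) is a standard function space.

The obstruction comes from maps which are null-homotopic for each value of a parameter, but all of whose composites are essential as families. This phenomenon is due to J.\,F.\,Adams \cite{Ad} and H.\,Toda. D.\,S.\,Kahn \cite{Ka} and J.\,L.\,Taylor \cite{Ta} brought it into shape theory, and A.\,N.\,Dranishnikov \cite{Dr} used a $K$-theoretic obstruction of the same kind for dimension-raising cell-like maps. Taylor's example, the closest in spirit to ours, comes from a sequence of such maps. A continuous family of near-homeomorphisms requires a densely ordered system of them, realized by open subsets of one Euclidean space. The main new step is an interpolation lemma which produces such a system (Lemma 2.4).

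Section 2 constructs a family of real functions on $\R^{n-1}$. In Section 3 we turn it into a family of near-homeomorphisms and deduce Theorem 1.1 and Corollary 1.1. Theorem 1.2 is proved in Section 4. All spaces are separable metrizable and all maps are continuous. Two maps are $\varepsilon$-close if their values are at distance less than $\varepsilon$ at every point. We write $D(r)$ and $O(r)$ for the closed and open balls of radius $r$ about the origin of the Euclidean space at hand. A map between subsets of products $Z \times Y$ is called f.p.\ (fiber preserving) if it preserves the $Z$-coordinate.

\section{Families of functions on Euclidean spaces}

In this section we construct a family of functions on $\R^m$, $m \geq 10$. Each member is a limit of functions whose sublevel sets are concentric topological balls, but the family as a whole carries a homotopy obstruction.

We regard $S^3$ as the group of unit quaternions in $\HH = \R \oplus \R^3$, with base point $1$. For $v \in \HH$ we write $v = v_0 + v'$, where $v_0 \in \R$ and $v' \in \R^3$. Quaternion products are denoted by a dot and composition of maps by juxtaposition. Let $\cF$ be the space of based maps $S^3 \to S^3$. A map $X \times S^3 \to Y$ is said to be {\it essential over} $X$ if it is not homotopic to any map which factors through the projection onto $X$.

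\subsection{A divisible family of maps of the 3-sphere} \mbox{}

We need the following standard facts at the prime $3$. Here $\beta$ is the Bockstein, $\mathcal P^1$ is the first Steenrod power, and $Q_1 = \mathcal P^1 \beta - \beta \mathcal P^1$.

\begin{fact}
(i) (\cite[Ch.\,XIII]{Td}) There is an element $\alpha \in \pi_6(S^3)$ of order $3$ such that $\mathcal P^1 : H^3 \to H^7$ is nonzero in the mod $3$ cohomology of $S^3 \cup_\alpha e^7$. \\
(ii) (\cite{Wu, Yg}) The first Morava $K$-theory $K(1)^\ast$, a summand of mod $3$ complex $K$-theory, is a multiplicative cohomology theory whose coefficient ring is the graded field $\mathbb F_3[v_1^{\pm 1}]$. For finite complexes the cross product gives a K\"unneth isomorphism. The first differential of its Atiyah--Hirzebruch spectral sequence is $d_5 = \pm v_1 Q_1$.
\end{fact}

\begin{lemma}
There exist a finite connected complex $V$ and maps $g : V \to \cF$, $x \mapsto g_x$, and $\mu : V \times V \to V$ with the following properties. \\
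{\rm (i)} Each $g_x$ is null-homotopic, and $g_x(a) = 1$ whenever $a_0 \geq -1/2$. \\
{\rm (ii)} The maps $(x, y) \mapsto g_{\mu(x, y)}$ and $(x, y) \mapsto g_x g_y$ from $V \times V$ to $\cF$ are homotopic. \\
{\rm (iii)} For every $l \geq 1$ the map
\[ G_l : V^l \times S^3 \to S^3, \qquad G_l(x_1, \dots, x_l, a) = g_{x_1} \cdots g_{x_l}(a), \]
is not null-homotopic.
\end{lemma}

\begin{proof}
Let $P = S^3 \cup_3 e^4$. Since $3\alpha = 0$, the map $\alpha$ extends to a based map $\gamma : P \wedge S^3 = S^6 \cup_3 e^7 \to S^3$. We write $\gamma_x(a) = \gamma(x \wedge a)$. Put $V = P \wedge P$ and $g_{x \wedge y} = \gamma_x \gamma_y$. Since $V$ is connected and its base point gives the constant map, each $g_x$ is null-homotopic.

We first prove (iii). In the mapping cone $C = S^3 \cup e^7 \cup e^8$ of $\gamma$, both $\mathcal P^1 : H^3 \to H^7$ and $\beta : H^7 \to H^8$ are isomorphisms, and $H^4 = 0$. Hence $Q_1 \neq 0$ on $H^3(C; \mathbb F_3)$. By Fact 2.1(ii) the generator $\iota \in \widetilde{K(1)}{}^3(S^3)$ does not extend over $C$. By exactness $\gamma^\ast \iota \neq 0$, so $\gamma^\ast \iota$ is the suspension of a nonzero class $u \in \widetilde{K(1)}{}^0(P)$. Define $\Gamma_l : P^l \times S^3 \to S^3$ by $\Gamma_l(x_1, \dots, x_l, a) = \gamma_{x_1} \cdots \gamma_{x_l}(a)$. Then $\Gamma_1^\ast \iota = u \times \iota$ and $\Gamma_l = \Gamma_1(id \times \Gamma_{l-1})$. Therefore
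\[ \Gamma_l^\ast \iota = u \times \cdots \times u \times \iota, \]
which is nonzero by the K\"unneth isomorphism. Since $\Gamma_{2l}$ factors through $G_l$, we obtain (iii).

For (ii) we use the rotation argument of M.\,G.\,Barratt and P.\,J.\,Hilton \cite{BH}. Since $P$ is a double suspension, we can write $V = V_0 \wedge S^3$. Define
\[ \mu(w \wedge a, y) = w \wedge g_y(a) \qquad (w \in V_0, \ a \in S^3, \ y \in V). \]
Let $\hat g : V_0 \wedge S^3 \wedge S^3 \to S^3$ be the map $\hat g(w \wedge a \wedge b) = g_{w \wedge a}(b)$. For the moment identify $(S^3, 1)$ with $(\R^3 \cup \infty, \infty)$, so that $S^3 \wedge S^3 = (\R^3 \times \R^3) \cup \infty$. Let
\[ R_\theta(a, b) = (a \cos\theta - b \sin\theta, \ a \sin\theta + b \cos\theta). \]
The based maps $F_{y, \theta} = R_\theta^{-1} (id \wedge g_y) R_\theta$ satisfy $F_{y, 0} = id \wedge g_y$ and $F_{y, \pi/2} = g_y \wedge id$. Hence, for $x = w \wedge a$, the formula $b \mapsto \hat g(w \wedge F_{y, \theta}(a \wedge b))$ gives a homotopy from $g_x g_y$ to $g_{\mu(x, y)}$, continuous in $(x, y)$.

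Finally, precompose all the $g_x$ with one based map of $S^3$ which is based homotopic to the identity and sends the cap $\{ a_0 \geq -1/2 \}$ to $1$. This changes $g$ by a homotopy. So it preserves (ii) and (iii), and it gives (i).
\end{proof}

\subsection{Embeddings of a thickened 3-sphere into itself} \mbox{}

Fix $m \geq 10$ and put
\[ N = S^3 \times \R^{m-3} = S^3 \times \HH \times \R^3 \times \R^{m-10}, \qquad N(r) = S^3 \times D(r). \]
Thus $N(0) = S^3 \times \{ 0 \}$. The map $\nu(w) = (1 + w)/|1 + w|$ is a homeomorphism of $\R^3$ onto an open hemisphere of $S^3$. For $x \in V$ define $E_x : N \to N$ by
\[ E_x(b, v, w, u) = (g_x(b) \cdot \nu(w), \ e^{v_0} b, \ v', \ u). \]
The second and third coordinates of the image determine $b$ and $v$, and then the first determines $w$. It follows that $(x, z) \mapsto (x, E_x(z))$ is an open embedding of $V \times N$ into itself. For $(a, 0) \in N(0)$ we have
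\begin{equation}
E_x(a, 0) = (g_x(a), a, 0, 0), \qquad E_x E_y(a, 0) = (g_x g_y(a), \ e^{a_0} g_y(a), \ a', \ 0).
\end{equation}
If $Z$ is a compactum and $\xi : Z \to V$ is a map, then $E_\xi$ denotes the f.p.\ open embedding of $Z \times N$ into itself which is $E_{\xi(z)}$ over $z$.

\begin{lemma}
Suppose $A \subset E_\xi(Z \times N)$ is compact and $G$ is an open neighborhood of $E_\xi(Z \times N(0))$ in $Z \times N$. Then some f.p.\ homeomorphism of $Z \times N$ carries $A$ into $G$.
\end{lemma}

\begin{proof}
By compactness there are $0 < r < R$ with $A \subset E_\xi(Z \times N(R))$ and $E_\xi(Z \times N(r)) \subset G$. Take a compactly supported homeomorphism $\theta$ of $N$ with $\theta(N(R)) = N(r)$, and extend $E_\xi (id \times \theta) E_\xi^{-1}$ by the identity.
\end{proof}

The next lemma converts the homotopies of Lemma 2.1 into homeomorphisms. It uses only shears, in the manner of V.\,Klee \cite{Kl}, so no general position in the parameters is needed.

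\begin{lemma}
{\rm (i)} For each $x \in V$, every compact subset of $E_x(N)$ lies in an open subset of $N$ homeomorphic to $\R^m$. \\
{\rm (ii)} There is an f.p.\ homeomorphism $k = (k_{x, y})$ of $(V \times V) \times N$ such that $k_{x, y} E_{\mu(x, y)} = E_x E_y$ on $N(0)$.
\end{lemma}

\begin{proof}
(i) Since $g_x$ is null-homotopic, it extends to a map $c : \HH \to S^3$. The open set $G = \{ (b, v, w, u) : b \neq -c(v) \}$ contains $E_x(N(0))$ by (1). The shear $b \mapsto b \cdot c(v)^{-1}$ carries $G$ onto $(S^3 \setminus \{ -1 \}) \times \R^{m-3} \cong \R^m$. Now apply Lemma 2.2, with $Z$ a point, and pull $G$ back by the resulting homeomorphism.

(ii) By Lemma 2.1(ii) the map $(x, y, a) \mapsto g_{\mu(x, y)}(a)^{-1} \cdot g_x g_y(a)$ is homotopic to the constant map $1$. Hence it extends to a map $V \times V \times \HH \to S^3$, $(x, y, v) \mapsto c_{x, y}(v)$.

Next we define two homeomorphisms of $\HH \times \R^3$. Let $\chi$ be a homeomorphism of $\R$ with $\chi(t) = e^t$ for $|t| \leq 1$, and put $S(v, w) = (\chi(v_0) + w, v')$. Then $S(a, 0) = (e^{a_0}, a')$ for $a \in S^3$. For $y \in V$ and $|w| < 1$ put $s = \sqrt{1 - |w|^2}$ and
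\[ \omega_y(w) = \frac{e^s - e^{-s} g_y(-s + w)}{e^s - e^{-s}}, \qquad T_y(z, w) = (e^s + (z - e^s) \cdot \omega_y(w), \ w). \]
The quaternion $\omega_y(w)$ is nonzero because $e^s > e^{-s}$. By Lemma 2.1(i) it equals $1$ when $s \leq 1/2$. So $T_y$ extends by the identity to a homeomorphism of $\HH \times \R^3$, and $T_y^{\pm 1}$ depend continuously on $y$. We have
\[ T_y(e^{a_0}, a') = (e^{a_0} g_y(a), a') \qquad (a \in S^3). \]
Indeed, if $a_0 \geq 0$, then $T_y$ fixes this point and $g_y(a) = 1$. If $a_0 < 0$, then $a_0 = -s$ and the equality follows from the definition of $\omega_y$. By (1), the homeomorphisms
\[ k_{x, y}(b, v, w, u) = (b \cdot c_{x, y}(v), \ T_y S(v, w), \ u) \]
have the required property.
\end{proof}

Let $Z$ be a compactum and $\xi : Z \to V$ a map. Suppose $A \subset U \subset Z \times N$, where $A$ is compact and $U$ is open. We say that $(A, U)$ {\it has type} $\xi$ if there is an f.p.\ homeomorphism $\varphi : Z \times N \to U$ with $A \subset \varphi E_\xi(Z \times N)$.

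\begin{lemma}
Suppose $\xi, \eta : Z \to V$ are maps and $(A, U)$ has type $\mu(\xi, \eta)$. Then there is an open set $U'$ with compact closure $A'$ such that $(A, U')$ has type $\eta$ and $(A', U)$ has type $\xi$.
\end{lemma}

\begin{proof}
Let $\varphi : Z \times N \to U$ be as in the definition, and let $k$ be the f.p.\ homeomorphism of $Z \times N$ which is $k_{\xi(z), \eta(z)}$ over $z$. By Lemma 2.3(ii) the open set $G = k^{-1} E_\xi E_\eta(Z \times N)$ contains $E_{\mu(\xi, \eta)}(Z \times N(0))$. Lemma 2.2 gives an f.p.\ homeomorphism $k'$ with $k' \varphi^{-1}(A) \subset G$. Then $\psi = \varphi (k k')^{-1}$ is an f.p.\ homeomorphism of $Z \times N$ onto $U$, and
\[ A = \psi E_\xi E_\eta(C) \]
for a compact set $C \subset Z \times N$.

Choose $R$ with $E_\eta(C) \subset Z \times N(R)$, and a homeomorphism $\theta$ of $N$ onto the interior of $N(R + 1)$ which is the identity on $N(R)$. Put $\varphi' = \psi E_\xi (id \times \theta)$ and $U' = \varphi'(Z \times N)$. Since $A = \varphi' E_\eta(C)$, the pair $(A, U')$ has type $\eta$. The closure of $U'$ is the compact set $A' = \psi E_\xi(Z \times N(R + 1))$, so $\psi$ shows that $(A', U)$ has type $\xi$.
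\end{proof}

\subsection{Construction of the functions} \mbox{}

We now apply Lemma 2.4 infinitely often, over a parameter space on which every type can be divided.

\begin{proposition}
For $m \geq 10$ there exist a compactum $X$, an open set $N \subset \R^m$ with $D(1) \subset N \subset O(2)$, and maps $\rho : X \times \R^m \to [0, \infty)$, $(x, y) \mapsto \rho_x(y)$, and $\zeta : X \times S^3 \to N$ with the following properties. \\
{\rm (i)} $\rho_x^{-1}([0, 1)) \subset D(1)$, $\rho_x^{-1}([0, 2)) \subset N$ and $\rho_x(\zeta(x, a)) \leq 1$ for all $x$ and $a$. \\
{\rm (ii)} The map $\zeta : X \times S^3 \to N$ is essential over $X$. \\
{\rm (iii)} Each $\rho_x$ is a uniform limit of functions $y \mapsto |h(y)|$, where $h$ is a homeomorphism of $\R^m$ which is the identity outside $O(2)$.
\end{proposition}

\begin{proof}
Let $J$ range over the dyadic intervals $[(i-1)/2^j, i/2^j]$ in $I = [0, 1]$, and let $J^-$ and $J^+$ be the left and right halves of $J$. Put
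\[ X = \Big\{ (x_J) \in \prod_J V \, : \, x_J = \mu(x_{J^+}, x_{J^-}) \ \text{for all} \ J \Big\}, \]
and let $\xi_J : X \to V$ be the coordinate maps. Thus $X$ is the inverse limit of a sequence $V \leftarrow V^2 \leftarrow V^4 \leftarrow \cdots$ whose bonding maps are products of copies of $\mu$. With $N$ as in \S2.2, put
\[ A_0 = E_{\xi_I}(X \times N(1)), \qquad U_1 = X \times N, \qquad \zeta(x, a) = E_{x_I}(a, 0). \]
The pair $(A_0, U_1)$ has type $\xi_I$. By Lemma 2.4 and induction we obtain, for each dyadic rational $r \in (0, 1)$, an open set $U_r$ with compact closure $A_r$, such that
\begin{equation}
(A_r, U_{r'}) \ \text{has type} \ \xi_J \ \text{for every dyadic interval} \ J = [r, r'].
\end{equation}
In particular $A_r \subset U_{r'}$ whenever $r < r'$.

By (1) the point $o = \zeta(x, 1)$ does not depend on $x$, and $A_0$ is a neighborhood of $X \times \{ o \}$. Since $X$ is compact, $A_0$ contains the product of $X$ and a neighborhood of $o$. Embed $N$ in $\R^m$ as a bounded open tubular neighborhood of a 3-sphere, with $o$ at the origin. After a radial homeomorphism of $\R^m$ we may assume that
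\[ X \times D(1) \subset A_0 \qquad \text{and} \qquad N \subset O(2). \]
Define $q : X \times \R^m \to [0, 1]$ by $q(x, y) = \inf \{ r : (x, y) \in U_r \}$ on $U_1$ and $q = 1$ elsewhere. As in Urysohn's lemma, $q$ is continuous. It satisfies $q = 0$ on $A_0$, $q \leq r$ on $U_r$, and $q \geq r$ outside $A_r$. Put
\[ \rho_x(y) = \begin{cases} 1 + q(x, y) & (1 \leq |y| \leq 2), \\ |y| & \text{otherwise}. \end{cases} \]
Then $\rho$ is continuous and (i) holds.

(ii) Let $G : X \times S^3 \to S^3$ be $\zeta$ followed by the projection $N \to S^3$. By (1), $G(x, a) = g_{x_I}(a)$. Suppose $\zeta$ is not essential over $X$. Then $G$ is homotopic to a map which factors through $X$. Since $G$ is constant on $X \times \{ 1 \}$, it follows that $G$ is null-homotopic.

Homotopy classes of maps into a polyhedron are continuous with respect to inverse limits of compacta \cite[Ch.\,I, \S5]{MS}. Hence for some $j$ the map $V^{2^j} \times S^3 \to S^3$, obtained by composing $G_1$ with the bonding map $V^{2^j} \to V$, is already null-homotopic. By repeated use of Lemma 2.1(ii) this map is homotopic to $G_{2^j}$, with the intervals listed from right to left. This contradicts Lemma 2.1(iii).

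(iii) We use the engulfing argument of M.\,Brown \cite{Br2}. Fix $x \in X$ and $l = 2^j$, $j \geq 1$. For $0 \leq i < l$ let $C_i \subset \R^m$ be the fiber of $A_{i/l}$ over $x$, and for $0 \leq i \leq l$ let $D_i = D(1 + i/l)$. By (2) and Lemma 2.3(i) there are open sets $W_i \cong \R^m$ $(1 \leq i < l)$ with
\[ C_{i-1} \subset W_i \qquad \text{and} \qquad \{ x \} \times W_i \subset U_{i/l}. \]
Thus $D_0 \subset W_1 \subset W_2 \subset \cdots \subset O(2)$. We construct homeomorphisms $f_0 = id, f_1, \dots, f_{l-1}$ of $\R^m$, equal to the identity outside $O(2)$, such that
\[ f_i = f_{i-1} \ \text{on} \ D_{i-1} \qquad \text{and} \qquad C_{i-1} \subset f_i(D_i) \subset W_i \qquad (1 \leq i < l). \]

Suppose $f_{i-1}$ is given. Then $f_{i-1}(D_{i-1}) \subset W_i$. Precomposing $f_{i-1}$ with a radial homeomorphism which is fixed on $D_{i-1}$ and outside $O(2)$, we obtain $f'$ with $f'(D_i) \subset W_i$. The boundary of $f'(D_i)$ is bicollared. So by the generalized Schoenflies theorem \cite{Br1} there is a homeomorphism $W_i \cong \R^m$ under which $f'(D_i)$ is a round ball. In these coordinates take a compactly supported radial homeomorphism which fixes the compact subset $f'(D_{i-1})$ of the interior of this ball and expands the ball over $C_{i-1}$. Extend it by the identity outside $W_i$, and compose it with $f'$ to obtain $f_i$.

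Let $h = f_{l-1}^{-1}$. On $D(1)$ and outside $O(2)$ we have $|h(y)| = |y| = \rho_x(y)$. Any other $y$ satisfies $h(y) \in D_i \setminus D_{i-1}$ for some $1 \leq i \leq l$. Then $q(x, y) \leq i/l$, since $y \in W_i$ if $i < l$. Also $q(x, y) \geq (i - 2)/l$, since $y \notin C_{i-2}$ if $i \geq 2$. Hence $\big| \rho_x(y) - |h(y)| \big| \leq 2/l$ for all $y$.
\end{proof}

\section{Families of near-homeomorphisms of manifolds}

This section is devoted to Theorem 1.1 and Corollary 1.1. We begin with Euclidean space. Let $n = m + 1 \geq 11$ and write the points of $\R^n = \R^m \times \R$ as $(y, t)$. Put
\[ B = D(3) \times [-4, 4], \qquad \R^n_- = \{ t < 0 \}, \qquad z_0 = (0, -1). \]
Let $X$, $N$, $\rho$ and $\zeta$ be as in Proposition 2.1.

\begin{lemma}
There exist a map $p : X \times \R^n \to \R^n$, a subset $Y \subset \R^n$ and a map $\sigma : X \times S^3 \to Y$ such that \\
{\rm (i)} each $p_x$ is a uniform limit of homeomorphisms of $\R^n$ supported in $B$, \\
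{\rm (ii)} $p_x(\sigma(x, a)) = z_0$ and $p_x^{-1}(\R^n_-) \subset Y$ for all $x$ and $a$, \\
{\rm (iii)} $\sigma : X \times S^3 \to Y$ is essential over $X$.
\end{lemma}

\begin{proof}
In the half-plane $[0, \infty) \times \R$ consider the open subset
\[ \Sigma = \big( [0, 1) \times (-2, 2) \big) \cup \big( [0, 2) \times (1, 2) \big). \]
There is a homeomorphism $(\lambda, \tau)$ of the half-plane, with compact support in $\Sigma$, such that $\tau = -1$ on the segment $[0, 1] \times \{ 3/2 \}$. To obtain it, shrink this segment horizontally onto $[0, 1/2] \times \{ 3/2 \}$ within the second rectangle, and then push it down within the first. Note that $\tau(r, t) = t$ outside $\Sigma$.

Let $C = D(2) \times [-3, 3]$, and let $\kappa(y, t)$ be the minimum of $1$ and the distance from $(y, t)$ to $C$. Define
\[ p_x(y, t) = \big( \kappa(y, t) \, y, \ \tau(\rho_x(y), t) \big). \]

(i) The function $\tau$ is uniformly continuous. So by Proposition 2.1(iii) it suffices to approximate the map
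\[ p^h(y, t) = \big( \kappa(y, t) \, y, \ \tau(|h(y)|, t) \big), \]
where $h$ is a homeomorphism of $\R^m$ supported in $D(2)$. The Alexander trick gives a level preserving homeomorphism $H(y, t) = (h_t(y), t)$ supported in $C$, with $h_t = h$ for $|t| \leq 2$. Since $(\lambda, \tau)$ preserves the edge of the half-plane, rotation about the $t$-axis yields a homeomorphism
\[ \Phi(y, t) = \big( \lambda(|y|, t) \, y/|y|, \ \tau(|y|, t) \big), \qquad \Phi(0, t) = (0, \tau(0, t)), \]
also supported in $C$. For $0 \leq \delta \leq 1$ put $c_\delta(y, t) = (\max \{ \kappa(y, t), \delta \} \, y, \ t)$. For fixed $t$ the function $\kappa$ is a nondecreasing function of $|y|$. So if $\delta > 0$, then $c_\delta$ is a homeomorphism supported in $B$.

We have $c_0 \Phi H = p^h$. Indeed, outside $C$ both maps equal $c_0$. On $C$ their first coordinates vanish, and their second coordinates $\tau(|h_t(y)|, t)$ and $\tau(|h(y)|, t)$ agree because $\tau(r, t) = t$ for $|t| \geq 2$. Hence the homeomorphisms $c_\delta \Phi H$ converge uniformly to $p^h$ as $\delta \to 0$.

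(ii) Put $\sigma(x, a) = (\zeta(x, a), 3/2)$ and $Y = Y_1 \cup Y_2$, where
\[ Y_1 = \{ t \leq 0 \} \cup (D(1) \times \R), \qquad Y_2 = N \times [1, \infty). \]
Since $\sigma(x, a) \in C$ and $\rho_x(\zeta(x, a)) \leq 1$, we have $p_x(\sigma(x, a)) = z_0$. If $p_x(y, t) \in \R^n_-$, then $t < 0$ or $(\rho_x(y), t) \in \Sigma$. In either case $(y, t) \in Y$ by Proposition 2.1(i).

(iii) The sets $Y_1$ and $Y_2$ are closed in $Y$, and they meet in $D(1) \times [1, \infty)$. Let $r : \R^m \to D(1)$ be a retraction. Define $\Lambda : Y \to N$ by $\Lambda(y, t) = r(y)$ on $Y_1$ and $\Lambda(y, t) = y$ on $Y_2$. Then $\Lambda$ is continuous and $\Lambda \sigma = \zeta$. So (iii) follows from Proposition 2.1(ii).
\end{proof}

Next we place this family in a manifold, and restate (ii) in a form which survives small perturbations.

\begin{lemma}
Let $M$ and $\cU$ be as in Theorem 1.1. There exist a map $p : X \to \cU$, a subset $Y \subset M$, a map $\sigma : X \times S^3 \to Y$ essential over $X$, a contractible open set $O \subset M$ and an $\varepsilon > 0$ with the following property:
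\begin{itemize}
\item[$(\ast)$] If $x \in X$, $f \in \cC(M)$ and $d(f, p_x) < \varepsilon$, then $f \sigma(\{ x \} \times S^3) \subset O$ and $f^{-1}(O) \subset Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $h_0 \in \cU \cap \cH_K(M)$. Right composition with $h_0$ is an isometry of $\cC(M)$ which preserves $\oH_K(M)$. If $(p, Y, \sigma, O, \varepsilon)$ works for $\cU h_0^{-1}$, then $(p h_0, h_0^{-1}(Y), h_0^{-1} \sigma, O, \varepsilon)$ works for $\cU$. So we may assume that $id_M \in \cU$.

The set $M \setminus K$ contains open sets $W$ of arbitrarily small diameter which are homeomorphic to $\R^n \times L$, where $n \geq 11$ and $L$ is a point or $Q$. (For a $Q$-manifold take, in a chart, the product of $n$ small open intervals and the remaining factors of $Q$, with $n$ large.) We identify $W$ with $\R^n \times L$. Denote the objects of Lemma 3.1 by $p'$, $Y'$, $\sigma'$, and fix a point $l_0 \in L$. Let $p_x$ be $p'_x \times id_L$ on $W$ and the identity elsewhere. Since $B \times L$ is compact, Lemma 3.1(i) shows that $p$ is a map into $\oH_K(M)$. Its image lies in $\cU$ if $W$ is small enough.

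Put $Y = Y' \times L$ and $\sigma = (\sigma', l_0)$. The projection onto $Y'$ shows that $\sigma$ is essential over $X$. Let $O$ be the product of $L$ and the open ball of radius $1/2$ about $z_0$. Choose $\varepsilon > 0$ so that the $\varepsilon$-neighborhood of $(z_0, l_0)$ lies in $O$ and the $\varepsilon$-neighborhood of $O$ lies in $\R^n_- \times L$. If $d(f, p_x) < \varepsilon$, then Lemma 3.1(ii) gives $f \sigma(x, a) \in O$ and $f^{-1}(O) \subset p_x^{-1}(\R^n_- \times L) \subset Y$.
\end{proof}

\noindent {\bf Proof of Theorem 1.1.}
Take the data of Lemma 3.2 and a contraction $r_t$ of $O$, with $r_0 = id$ and $r_1$ constant. Suppose a map $h : X \to \cH(M)$ is $\varepsilon$-close to $p$. By $(\ast)$ the formula
\[ (x, a) \mapsto h_x^{-1} r_t h_x (\sigma(x, a)) \qquad (0 \leq t \leq 1) \]
defines a homotopy in $Y$ from $\sigma$ to a map which does not depend on $a$. This is impossible, since $\sigma$ is essential over $X$. \qed

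\vskip 3mm
\noindent {\bf Proof of Corollary 1.1.}
Take $p$ and $\varepsilon$ from Theorem 1.1 with $\cU = \oH(M)$. If $\varphi : \oH(M) \to \cH(M)$ were $\varepsilon$-close to the identity, then $\varphi p$ would be $\varepsilon$-close to $p$. If a homotopy $\varphi_t$ as in the statement existed, then by the compactness of $X$ the map $\varphi_t p : X \to \cH(M)$ would be $\varepsilon$-close to $p$ for small $t > 0$. \qed

\section{The spaces of near-homeomorphisms and cell-like maps}

It remains to prove Theorem 1.2.

\subsection{Basic facts on ANRs and cell-like maps} \mbox{}

A nonempty compact subset of an ANR is cell-like if it contracts to a point in each of its neighborhoods. A map between locally compact ANRs is cell-like if it is proper and all its point inverses are cell-like.

\begin{fact}
(i) Open subsets and finite products of ANRs are ANRs, and $\cC(M)$ is an ANR. A map from a closed subset of a space into an ANR extends over a neighborhood. A map from a compactum into an ANR is a uniform limit of maps which factor through compact polyhedra. (See \cite[Ch.\,I]{MS}.) \\
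(ii) (\cite{Ha2}) A cell-like map between locally compact ANRs is a homotopy equivalence. \\
(iii) $\oH(M) \subset \CE(M)$.
\end{fact}

For (iii), let $f \in \oH(M)$, $y \in M$, and let $U$ be an open neighborhood of the nonempty set $f^{-1}(y)$. Choose a compact contractible neighborhood $D$ of $y$ disjoint from $f(M \setminus U)$. Every homeomorphism $h$ close enough to $f$ satisfies $f^{-1}(y) \subset h^{-1}(D) \subset U$.

\subsection{Failure of the ANR property} \mbox{}

The next lemma is the counterpart of Theorem 1.1 in which the approximating maps need only be cell-like, but their parameter space is an ANR.

\begin{lemma}
Let $p$ and $\varepsilon$ be as in Lemma 3.2. If $Z$ is a locally compact ANR and $\pi : X \to Z$ and $f : Z \to \CE(M)$ are maps, then $f \pi$ is not $\varepsilon$-close to $p$.
\end{lemma}

\begin{proof}
Suppose it is. Replacing $Z$ by an open neighborhood of $\pi(X)$, we may assume that every $f_z$ is at distance less than $\varepsilon$ from some $p_x$. Then $f_z^{-1}(O) \subset Y$ for all $z \in Z$ by $(\ast)$. The map
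\[ F : Z \times M \to Z \times M, \qquad F(z, y) = (z, f_z(y)), \]
is cell-like. Hence so is its restriction $\Omega \to Z \times O$, where $\Omega = F^{-1}(Z \times O) \subset Z \times Y$. By Fact 4.1(ii) this restriction is a homotopy equivalence.

By $(\ast)$ we have two maps $\sigma_0, \sigma_1 : X \times S^3 \to \Omega$,
\[ \sigma_0(x, a) = (\pi(x), \sigma(x, a)), \qquad \sigma_1(x, a) = (\pi(x), \sigma(x, 1)). \]
The maps $F \sigma_0$ and $F \sigma_1$ have the same first coordinate and $O$ is contractible, so they are homotopic in $Z \times O$. Therefore $\sigma_0$ and $\sigma_1$ are homotopic in $\Omega$. Projecting to $Y$, we find that $\sigma$ is not essential over $X$, a contradiction.
\end{proof}

\noindent {\bf Proof of Theorem 1.2.}
(i) Let $\cU$ be a nonempty open subset of $\oH_K(M)$ and let $p : X \to \cU$ be given by Lemma 3.2. We show that no subspace $\mathcal A$ with $p(X) \subset \mathcal A \subset \CE(M)$ is an ANR. By Fact 4.1(iii) this covers both $\cU$ and $\CE(M)$. Embed $X$ in $Q$. If $\mathcal A$ were an ANR, then $p$ would extend to a map $f : Z \to \mathcal A$ on an open neighborhood $Z$ of $X$ in $Q$. Since $Z$ is a locally compact ANR, this contradicts Lemma 4.1.

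(ii) The space $\oH_\partial(D^n)$ is closed in $\cC(D^n)$, so it is complete and separable. By (i) it is not an ANR. Extend its elements to $\R^n$ by the identity. The Alexander homotopy, given by $f_t(y) = t f(y/t)$ for $0 < t \leq 1$ and $f_0 = id$, preserves $\oH_\partial(D^n)$ and satisfies $d(f_t, id) = t \, d(f, id)$. Hence it contracts the whole space, and it contracts each open ball about $id$ within itself. Right composition with an element of $\cH_\partial(D^n)$ is an isometry. So the open balls about points of the dense subset $\cH_\partial(D^n)$ are contractible, and they form a base. \qed

\vskip 3mm
Although $X$ is infinite-dimensional, Lemma 4.1 has a consequence for polyhedral families. In a parametrized approximation theorem whose hypothesis concerns each map separately, the constants must depend on the parameter space.

\begin{proposition}
For $M$ as in Theorem 1.1 there is an $\varepsilon_0 > 0$ with the following property. For every $\delta > 0$ there exist a compact polyhedron $Z$ and a map $f : Z \to \cC(M)$ such that each $f_z$ is $\delta$-close to a homeomorphism, but no map $Z \to \CE(M)$ is $\varepsilon_0$-close to $f$.
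\end{proposition}

\begin{proof}
Let $p$ and $\varepsilon$ be as in Lemma 3.2 and put $\varepsilon_0 = \varepsilon/2$. The open $\delta$-neighborhood $\mathcal N$ of $\cH(M)$ in $\cC(M)$ is an ANR containing $p(X)$. By Fact 4.1(i) there are a compact polyhedron $Z$ and maps $\pi : X \to Z$ and $f : Z \to \mathcal N$ such that $f \pi$ is $\varepsilon_0$-close to $p$. If $f' : Z \to \CE(M)$ were $\varepsilon_0$-close to $f$, then $f' \pi$ would be $\varepsilon$-close to $p$, contrary to Lemma 4.1.
\end{proof}

\begin{remark}
Our results do not decide the Homeomorphism Group Problem. The same construction works in $Q$-manifolds, where the group is an ANR, so it cannot by itself give a counterexample. They also leave the two questions of \S1 undecided for $n \leq 10$. The number $11 = 3 + 7 + 1$ counts the 3-sphere, the normal directions used in Lemma 2.3(ii) and the coordinate $t$ of Lemma 3.1, and we do not claim that it is optimal.
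\end{remark}

\end{document}
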